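\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Embeddings into Reduced Free Group $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\B}{{\mathbb B}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\hh}{{\mathcal H}}
\newcommand{\jj}{{\mathcal J}}
\newcommand{\mm}{{\mathcal M}}
\newcommand{\Cr}{C^*_{\mathrm r}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\re}{Re}
\begin{document}
\begin{abstract}
Nuclear $*$-homomorphisms into well-behaved simple $C^*$-algebras
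are classified by $K$-theory and traces.
We prove a classification theorem for maps which need not be nuclear.
An embedding of a UCT $C^*$-algebra with free $K$-groups into
$\Cr\F_n$ is determined, up to approximate unitary equivalence,
by the induced embedding into the free group factor and by
a refinement of $K_1$. We also find the range of this invariant.
It follows that the automorphism group of $\Cr\F_n$,
modulo approximately inner automorphisms, is
$\Out(L\F_n)\times(\T^n\rtimes\mathrm{GL}_n\Z)$.
The proof converts a tensor norm estimate, by duality, into
completely positive approximations on the corners of small trace.
\end{abstract}
\maketitle

\section{Introduction}
In Elliott's program, one classifies $C^*$-algebras by first
classifying the $*$-homomorphisms between them up to approximate
unitary equivalence. See \cite{rordam} for the classical theory.
For nuclear maps, such a classification is now available in great
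generality \cite{sch2}\cite{cgstw}\cite{hw}.
Isomorphism theorems have recently been found also for non-nuclear
reduced free products \cite{hp}\cite{eln}\cite{shl}\cite{chs}.
They identify algebras, and leave the problem of classifying
non-nuclear maps. As far as we know, this problem has been open
even for the automorphisms of the reduced free group $C^*$-algebra.
Which of them are approximately inner?
Which outer automorphisms of the free group factor do they induce?
We answer both questions by classifying embeddings into this algebra.

We fix $2\le n\le\infty$ and write $B=\Cr\F_n$ and $N=L\F_n$.
The canonical trace is $\tau$. It is extended to matrices without
normalization. The algebra $B$ is exact and simple, and $\tau$ is its
only tracial state. It satisfies the UCT \cite{cuntz}, and
$K_0(B)=\Z[1]$, while $K_1(B)$ is free abelian on the generators
\cite{pv}. It has stable rank one \cite{dhr} and strict comparison
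(\cite{agkp}; the case $n=\infty$ is due to R{\o}rdam).
The latter means that positive matrices $a,b$ over $B$ with
$d_\tau(a)<d_\tau(b)$ satisfy $a=\lim r_m^*br_m$ for some $r_m$,
where $d_\tau$ is the trace of the support projection.

We abbreviate ``(unital) completely positive'' to (u.)c.p.
Call a map \emph{factorable} if it is a composition of two c.p.\ maps
through a matrix algebra. The factorable maps form a convex cone,
whose point-norm closure consists of the nuclear maps.
Let $A$ be a unital $C^*$-algebra and $E\subset A$ be a finite subset,
always assumed to contain $1$. For a map $\rho$ from $E$ into
a $C^*$-algebra $D$, we put
\[
d_E(\rho)=\inf\{\,\max_{a\in E}\|\rho(a)-\nu(a)\| :
\nu\colon A\to D\mbox{ is factorable}\,\}.
\]
\begin{defn}\label{def}
A c.p.\ map $\theta\colon A\to N$ has \emph{nuclear small corners}
if for every finite $E\subset A$ and $\e>0$ there is $\delta>0$ such that
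\[
d_E(x^*\theta(\,\cdot\,)x)<\e
\]
for all contractions $x\in N$ with $\|x\|_2<\delta$.
\end{defn}
This definition resembles Ozawa's local characterization of weak
exactness \cite{ozawa}. There, operator space duality turns an
estimate for the minimal tensor norm into u.c.p.\ maps which
approximate a finite dimensional operator system in a von Neumann algebra.
We carry out a similar conversion on corners.
The inclusion $B\subset N$ is not nuclear, but the obstruction
disappears uniformly on the corners of small trace.

\begin{thm}\label{small}
The inclusion $\Cr\F_n\subset L\F_n$ has nuclear small corners.
\end{thm}

Our invariant has two parts.
We call $*$-homomorphisms $\p,\psi\colon A\to N$ \emph{weakly equivalent}
if there are unitaries $v_m\in N$ with
$\|v_m\p(a)v_m^*-\psi(a)\|_2\to0$ for all $a\in A$.
For a unital $C^*$-algebra $D$ with a tracial state $\tau$,
let $K_1^\tau(D)$ be the quotient of $\bigcup_k\mathcal U(\M_k(D))$
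by the subgroup of products $e^{2\pi ih_1}\cdots e^{2\pi ih_r}$
with $h_j$ self-adjoint and $\sum_j\tau(h_j)=0$.
It is an abelian group, and the de la Harpe--Skandalis determinant
\cite{hs} gives an exact sequence
\begin{equation}\label{det}
K_0(D)\stackrel{\tau}{\longrightarrow}\R
\longrightarrow K_1^\tau(D)\longrightarrow K_1(D)\longrightarrow0,
\end{equation}
where $t\in\R$ is sent to $[e^{2\pi it}]$.
In particular $K_1^\tau(B)=\T\oplus K_1(B)$.
For an embedding $\theta\colon A\to N$, we form $K_1^\tau(A)$ with the
trace $\tau\circ\theta$. All embeddings are unital.

\begin{thm}\label{main}
Let $A$ be a separable unital exact $C^*$-algebra which satisfies
the UCT and whose $K$-groups are free abelian.
\begin{enumerate}
\item\label{uni}
Two embeddings $A\to\Cr\F_n$ are approximately unitarily equivalent
in norm if and only if they are weakly equivalent and induce the same
map on $K_1^\tau$.
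\item\label{exi}
An embedding $\theta\colon A\to L\F_n$ is weakly equivalent to an
embedding into $\Cr\F_n$ if and only if it has nuclear small corners
and $\tau\circ\theta$ is integer valued on $K_0(A)$.
In this case, every homomorphism
$\alpha\colon K_1^\tau(A)\to K_1^\tau(\Cr\F_n)$ which is the identity
on $\T$ is induced by such an embedding.
\end{enumerate}
\end{thm}

The theorem applies to $A=\Cr\F_m$ with $m\geq2$, and then none of the
embeddings is nuclear. The freeness assumption spares us $K$-theory with
coefficients, and we do not treat more general $K$-groups.
We do not know whether Theorem~\ref{small} holds for all hyperbolic groups.

Let $G_n$ be the group of automorphisms of $\T\oplus K_1(B)$ which fix
$\T$ pointwise. For finite $n$, we have $G_n=\T^n\rtimes\mathrm{GL}_n\Z$.

\begin{cor}\label{aut}
Extension to $L\F_n$ and the action on $K_1^\tau$ give an isomorphism
\[
\Aut(\Cr\F_n)/\overline{\mathrm{Inn}}(\Cr\F_n)\cong\Out(L\F_n)\times G_n.
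\]
\end{cor}

Thus every automorphism of $L\F_n$ preserves $\Cr\F_n$ after an inner
perturbation, and every automorphism of $K_1(\Cr\F_n)$ is implemented
by a unitary in $L\F_n$ which normalizes $\Cr\F_n$.
The proof also shows that any isomorphism $L\F_m\to L\F_n$
(for their existence see \cite{openai}) has an inner perturbation
which maps $\Cr\F_m$ into $\Cr\F_n$.
Theorem~\ref{small} has a consequence for representations as well.

\begin{cor}\label{bidual}
One has $(\Cr\F_n)^{**}=L\F_n\oplus M$ with $M$ injective.
Hence, up to quasi-equivalence, the regular representation is the only
non-injective factor representation of $\Cr\F_n$.
\end{cor}

The proof of Theorem~\ref{small} combines strong convergence of random
matrices with concentration of measure, as do Hayes' approach to the
Peterson--Thom conjecture \cite{hayes} and Pisier's work \cite{pisier}.
The proof of Theorem~\ref{main} follows Schafhauser's method of
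trace-kernel extensions \cite{sch1}\cite{sch2}.
The new point is that this method can be run with maps which are nuclear
only after compression by the trace-kernel ideal, and that
Theorem~\ref{small} supplies such maps.

\section{Proofs}
Fix a free ultrafilter $\omega$ on $\mathbb N$, and write $D_\omega$ for the
norm ultrapower of $D$. If $A\subset\B(\hh)$ is exact, then this
inclusion is nuclear \cite{bo}. So the restriction to $A$ of any c.p.\ map on
$\B(\hh)$ is nuclear. Conversely, factorable maps extend to $\B(\hh)$
by Arveson's theorem.
We also use Haagerup's multipliers
$m_t(\lambda(g))=e^{-t|g|}\lambda(g)$, $t>0$ \cite{haagerup}.
They are u.c.p.\ maps from $N$ into $B$. As $t\to0$, they converge to the
identity pointwise, in $2$-norm on $N$ and in norm on $B$.

\begin{lem}\label{dist}
Let $A$ be unital and exact, and let $E\subset A$ be finite.
\begin{enumerate}
\item
If $\rho\colon E\to D_\omega$ is represented by a bounded sequence
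$\rho_m\colon E\to D$, then $d_E(\rho)=\lim_\omega d_E(\rho_m)$.
\item
For $\rho\colon E\to B$, the number $d_E(\rho)$ does not change
if $B$ is replaced by $N$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion is essentially due to Dadarlat \cite{dad}.
Take factorable maps $\nu_m$ which attain $d_E(\rho_m)$ up to $1/m$.
They are uniformly bounded because $1\in E$. Their extensions define a
c.p.\ map $\B(\hh)\to D_\omega$, which proves ``$\le$''.
The opposite inequality holds because c.p.\ maps $\M_k\to D_\omega$ lift.
For the second assertion, replace a factorable $\nu\colon A\to N$
by $m_t\circ\nu$ with $t$ small.
\end{proof}

Let $U=(U_j)$ be independent Haar unitary matrices of size $d$, one for
each generator of $\F_n$, and let $g(U)$ be the value of $g\in\F_n$ at $U$.
We need three facts.
\begin{itemize}
\item[(R1)]
Fix $r$, $q$ and $\e>0$. The probability that
$\|P(U)\|>(1+\e)\|P(\lambda)\|$ tends to zero as $d\to\infty$,
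uniformly over the $*$-polynomials $P$ of degree at most $q$ in $r$
variables with coefficients in $\M_k$, $k\le d$
(Theorem 1.5 in \cite{cgv}; see \cite{bc} for an earlier result).
\item[(R2)]
There is an absolute constant $\kappa>0$ such that
$\mathbb P(f\geq\mathbb Ef+t)\le\exp(-\kappa dt^2/L^2)$ for every real
function $f$ of $U_1,\ldots,U_r$ which is $L$-Lipschitz for the
$\ell_2$-sum of the unnormalized Hilbert--Schmidt metrics \cite{mm}.
\item[(R3)]
For $g\neq e$, the normalized trace $\tr_dg(U)$ tends to zero in
probability \cite{voi}.
\end{itemize}
We first prove a version of Theorem~\ref{small} for the $1$-norm.
Put $\B=\B(\ell_2\F_n)$.

\begin{prop}\label{flat}
For every finite $E\subset\F_n$ and $\eta>0$, there is $\delta>0$ such
that each projection $p\in N$ with $\tau(p)\le\delta$ admits a u.c.p.\ map
$\Phi\colon\B\to pNp$ with
\[
\sum_{g\in E}\|\Phi(\lambda(g))-p\lambda(g)p\|_1\le6\eta\,\tau(p).
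\]
\end{prop}
\begin{proof}
Let $K=|E|$ and let $q\geq1$ bound the lengths of the elements of $E$.
Put $\kappa'=\kappa\eta^2/(Kq)^2$ and choose $\delta$ with
$8K\delta\log(1+2K/\eta)\le\kappa'$.
Let $p\neq0$ be given and put $k=\lceil\tau(p)d\rceil$, so that
$k\le2\delta d$ for large $d$.
For a family $c=(c_g)_{g\in E}$ of contractions in $\M_k$, define
\begin{align*}
f_c(U)&=\max_v\ \re\sum_g\tr_k(c_g\,v^*g(U)v),\\
\gamma(c)&=\max_\Phi\ \re\sum_g\tr_k(c_g\,\Phi(\lambda(g))).
\end{align*}
Here $v$ runs over the isometries $\mathbb C^k\to\mathbb C^d$, and $\Phi$
over the u.c.p.\ maps $\B\to\M_k$.

The formula $s_\Phi(a\otimes y^{\mathrm t})=\tr_k(y\Phi(a))$ identifies
these maps $\Phi$ with the states on $\B\otimes\M_k$ which extend $\tr_k$.
Put $X=\re\sum_g\lambda(g)\otimes c_g^{\mathrm t}$.
By the Hahn--Banach theorem,
\[
\gamma(c)=\max_\Phi s_\Phi(X)
=\inf\{\tr_ky : y=y^*\in\M_k,\ X\le1\otimes y\}.
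\]
Take such a $y$ with $\tr_ky<\gamma(c)+\eta$ and put $w=y+K+1\geq1$.
The polynomial $(1\otimes w^{-1/2})(X+K+1)(1\otimes w^{-1/2})$ is a
positive contraction. Let $\eta'=\eta/(2K+1+\eta)$.
By (R1), for $d$ larger than a bound independent of $c$, we have
\[
X(U)+K+1\le(1+\eta')(1\otimes w)
\]
with probability at least $1/2$.
Evaluating at the states associated with the maps $v^*(\,\cdot\,)v$,
we see that $f_c(U)\le\gamma(c)+2\eta$ on this event.

The function $f_c$ is $Kq/\sqrt k$-Lipschitz.
So (R2), applied to $-f_c$, gives $\mathbb Ef_c\le\gamma(c)+3\eta$
for large $d$. Applied to $f_c$, it then gives
\[
\mathbb P(f_c\geq\gamma(c)+4\eta)\le\exp(-\kappa'dk).
\]
The set of all $c$ has an $\eta/K$-net, for the maximum of the operator
norms, of cardinality at most $(1+2K/\eta)^{2Kk^2}\le\exp(\kappa'dk/2)$.
Both $f_c(U)$ and $\gamma(c)$ are $K$-Lipschitz in $c$.
Hence, with probability tending to one, $f_c(U)\le\gamma(c)+6\eta$
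for all $c$ simultaneously.
By the minimax theorem, every isometry $v$ then admits a u.c.p.\ map
$\Phi_v\colon\B\to\M_k$ with
\begin{equation}\label{matrix}
\sum_{g\in E}\tr_k|\Phi_v(\lambda(g))-v^*g(U)v|\le6\eta.
\end{equation}

By (R3), we can choose tuples $U^{(d)}$ which have this property for large
$d$, and for which $\lambda(g)\mapsto(g(U^{(d)}))_d$ defines a trace
preserving embedding of $N$ into the tracial ultraproduct
$\prod_\omega\M_d$. The projection $p$ is represented by projections
$v_dv_d^*$ of rank $k$. Let $\Phi$ be the ultraproduct of the maps
$v_d\Phi_{v_d}(\,\cdot\,)v_d^*$, followed by the trace preserving
conditional expectation onto $N$.
The desired estimate follows from (\ref{matrix}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
By linearity and density, it suffices to consider a finite set $E\subset\F_n$.
Let $K=|E|$ and $\e>0$. Choose first $L$ and then $\eta$ such that
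$12K/L+18e^L\eta<\e$, and take $\delta$ from Proposition~\ref{flat}.
We claim that for every projection $p$ with $\tau(p)\le\delta$,
there is a u.c.p.\ map $\Phi\colon\B\to pNp$ with
$\|\Phi(\lambda(g))-p\lambda(g)p\|\le\e$ for $g\in E$.

The u.c.p.\ maps form a point-ultraweakly compact convex set.
By separation, it is enough to find, for given $y_g\in pNp$ with
$\sum_g\|y_g\|_1\le1$, one such map satisfying
\begin{equation}\label{sep}
\Bigl|\sum_g\tau\bigl(y_g(\lambda(g)-\Phi(\lambda(g)))\bigr)\Bigr|\le\e.
\end{equation}
Put $h=p+\sum_g(|y_g|+|y_g^*|)$. Then $\tau(h)\le3$, and
$y_g=h^{1/2}c_gh^{1/2}$ with contractions $c_g$.
For $s\in[0,L)$, let $t_j=e^{s+jL}$ and let $p_j$ be the spectral
projection of $h$ for $[t_j,t_{j+1})$.
Finitely many $p_j$ are nonzero, and their sum is $p$.
Since $\|h^{1/2}\sum_{i<j}p_i\|\le t_j^{1/2}$, we have
\[
\Bigl\|y_g-\sum_jp_jy_gp_j\Bigr\|_1\le2\sum_jt_j^{1/2}\tau(p_jh^{1/2}).
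\]
A point $\mu\in[t_j,t_{j+1})$ of the spectrum of $h$ contributes
$\mu e^{-u/2}$ to the last sum, where $u=\log(\mu/t_j)$.
If $s$ is uniformly distributed in $[0,L)$, then so is $u$.
The right hand side therefore has mean at most $4\tau(h)/L$, and we
fix $s$ for which it is at most $12/L$.
Let $\Phi_j\colon\B\to p_jNp_j$ be given by Proposition~\ref{flat} and put
$\Phi=\sum_j\Phi_j$. Since $\|p_jy_gp_j\|\le e^Lt_j$, the left hand side of
(\ref{sep}) is at most
\[
\frac{12K}{L}+\sum_je^Lt_j\cdot6\eta\,\tau(p_j)
\le\frac{12K}{L}+6e^L\eta\,\tau(h)<\e.
\]
This proves the claim.

Now let $x\in N$ be a contraction with $\|x\|_2^2\le\e^2\delta$, and let
$p$ be the spectral projection of $xx^*$ for $(\e^2,1]$.
Then $\tau(p)\le\delta$ and $\|x-px\|\le\e$.
The map $x^*\Phi(\,\cdot\,)x$ is nuclear on $B$ and is within $3\e$ of
$x^*(\,\cdot\,)x$ on $\lambda(E)$.
\end{proof}

We turn to the classification. From now on, $A$ is as in
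Theorem~\ref{main}, and $u_j$ are unitary matrices over $A$ whose classes
form a basis of $K_1(A)$.

For a $C^*$-algebra $D$ with a tracial state, let
$J_D\triangleleft D_\omega$ consist of the $(x_m)$ with
$\lim_\omega\|x_m\|_2=0$. It is a $\sigma$-ideal \cite{kr}:
for every separable $C^*$-subalgebra $C\subset D_\omega$, there is a positive
contraction in $J_D\cap C'$ which acts as a unit on $J_D\cap C$.
Put $J=J_B$. Kaplansky's density theorem gives an extension
\[
0\longrightarrow J\longrightarrow B_\omega
\stackrel{Q}{\longrightarrow}N^\omega\longrightarrow0,
\]
where $N^\omega$ is the tracial ultrapower.
It is a $\mathrm{II}_1$ factor, so $K_0(N^\omega)=\R$ and
$K_1(N^\omega)=0$. Its unitaries are exponentials, and so lift to unitaries
in $B_\omega$. As $K_0(B)=\Z[1]$ and $B$ has stable rank one, projections in
$\M_k(B_\omega)$ have integer traces and are classified by them up to unitary
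equivalence. Comparing the six-term sequence with (\ref{det}), we obtain
\begin{equation}\label{kj}
K_0(J)=0,\qquad K_1(J)\cong K_1^\tau(B_\omega)\supset K_1^\tau(B).
\end{equation}
The isomorphism sends the class of a unitary in $1+\M_k(J)$ to the class of
the same unitary. It is bijective by the five lemma, since the exponential
map sends $[Q(h)]$ to $[e^{2\pi ih}]$ for a self-adjoint lift $h$ of a projection.
The inclusion in (\ref{kj}) follows from (\ref{det}) and the injectivity of
$K_1(B)\to K_1(B_\omega)$.

We call a c.p.\ map $\psi\colon A\to B_\omega$ \emph{tame} if
$x^*\psi(\,\cdot\,)x$ is nuclear for every $x\in J$.
We use the same word for maps into $\M_2(B_\omega)$, with
$\jj=\M_2(J)$ in place of $J$.
Unitary conjugation preserves tameness, and $\psi$ is tame if and only if
$\psi\oplus0$ is. By Theorem~\ref{small}, every c.p.\ map $A\to B$ has nuclear small
corners. By Lemma~\ref{dist}, it is therefore tame as a map into $B_\omega$.

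\begin{prop}\label{lift}
If an embedding $\theta\colon A\to N$ has nuclear small corners, then there is
a tame contractive c.p.\ map $\psi\colon A\to B_\omega$ with $Q\circ\psi=\theta$.
\end{prop}
\begin{proof}
Let $E$ be a finite subset of the unit ball of $A$ and let $\e>0$.
We first find a contractive c.p.\ map $\rho\colon A\to B$ and a contraction
$z\in N$ such that
\begin{equation}\label{rho}
\max_{a\in E}\|\rho(a)-\theta(a)\|_2<\e,\qquad
d_E\bigl(\rho-z^*\theta(\,\cdot\,)z\bigr)<\e,
\end{equation}
where $d_E$ is computed in $N$.
Let $\rho_0=m_t\circ\theta$. If $t$ is small, then
$\|\rho_0(a)-\theta(a)\|_2<\e/2$ for $a\in E$, and Chebyshev's inequality gives a
projection $p\in N$ with $\|1-p\|_2<\e/4$ and
$\|(\rho_0(a)-\theta(a))p\|<\e$ for $a\in E$.
Choose contractions $y_m\in B$ which converge to $p$ in $2$-norm, and put
$y=(y_m)\in N_\omega$. There is a positive contraction $f\in J_N$ which commutes
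with $y$, $p$ and $\rho_0(E)$, and satisfies $f(y-p)=y-p$.
Put $x=yf^{1/2}\in J_N$ and $z=p(1-f)^{1/2}$. For $a\in E$, we have
\[
y^*\rho_0(a)y=x^*\rho_0(a)x+z^*\rho_0(a)z,\qquad
\|z^*(\rho_0(a)-\theta(a))z\|<\e.
\]
Represent $x$ and $z$ by contractions $x_m$ and $z_m$.
Since $\rho_0$ has nuclear small corners,
$\lim_\omega d_E(x_m^*\rho_0(\,\cdot\,)x_m)=0$.
So $\rho=y_m^*\rho_0(\,\cdot\,)y_m$ and $z_m$ satisfy (\ref{rho})
for a suitable $m$.

Now take increasing finite sets $E_m$ whose union is dense in the unit ball.
Let $\rho_m$ and $z_m$ satisfy (\ref{rho}) for $E_m$ and $\e=1/m$, and put
$\psi=(\rho_m)$. For a contraction $(x_m)\in J$ and $E\subset E_m$, we have
\[
d_E(x_m^*\rho_m(\,\cdot\,)x_m)
\le1/m+d_E\bigl((z_mx_m)^*\theta(\,\cdot\,)z_mx_m\bigr).
\]
This tends to zero along $\omega$, so $\psi$ is tame by Lemma~\ref{dist}.
\end{proof}

Let $I$ be a separable stable $C^*$-algebra. A c.p.\ map
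$\sigma\colon A\to\mm(I)$ is \emph{weakly nuclear} if
$x^*\sigma(\,\cdot\,)x\colon A\to I$ is nuclear for all $x\in I$.
We write $\dot\sigma$ for the induced map into $\mm(I)/I$.
A \emph{Cuntz pair} $(\p,\psi)$ consists of two $*$-homomorphisms
$A\to\mm(I)$ with $\dot\p=\dot\psi$.
It induces maps $K_*(A)\to K_*(I)$. On $K_1$ the map is
$[u]\mapsto[\tilde\p(u)\tilde\psi(u)^*]$, where
$\tilde\p(u)=\p(u)+1-\p(1)$.
By the UCT, the freeness of $K_*(A)$ and \cite{ska}, the nuclear $KK$-groups of
$(A,I)$ are the groups of homomorphisms between their $K$-groups.
In this situation the standard theorems read as follows
(see \cite{sch1} and Section 2 in \cite{sch2}).
\begin{itemize}
\item[(K1)]
Let $\beta\colon A\to\mm(I)/I$ be an injective $*$-homomorphism with
$1\notin\beta(A)$. Suppose that $\overline{cIc^*}$ contains a stable
$C^*$-subalgebra which is full in $I$ whenever the image of $c\in\mm(I)$ is a nonzero
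element of $\beta(A)+\mathbb C1$. Then $\beta$ is \emph{absorbing}, that is,
$\beta\oplus\dot\sigma$ is conjugate to $\beta$ by a unitary in $\mm(I)$
for every weakly nuclear $*$-homomorphism $\sigma$ \cite{ek}\cite{gabe1}.
\item[(K2)]
If a $*$-homomorphism $\beta\colon A\to\mm(I)/I$ has a weakly nuclear contractive
c.p.\ lifting and its boundary maps $K_*(A)\to K_{*+1}(I)$ vanish, then
$\beta\oplus\dot\sigma$ lifts to a weakly nuclear $*$-homomorphism
for some weakly nuclear $*$-homomorphism $\sigma$.
\item[(K3)]
Every homomorphism $K_1(A)\to K_1(I)$ is induced by a weakly nuclear Cuntz pair.
\item[(K4)]
If a weakly nuclear Cuntz pair $(\p,\psi)$ induces zero on $K_0$ and $K_1$, then
there are a weakly nuclear $*$-homomorphism $\sigma$ and unitaries
$v_m\in1+\M_2(I)$ such that $\Ad v_m\circ(\p\oplus\sigma)\to\psi\oplus\sigma$
pointwise in norm \cite{de}.
\end{itemize}
The next lemma allows us to apply them to tame maps.

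\begin{lem}\label{model}
Let finitely many tame maps $A\to\M_2(B_\omega)$ and a countable subset of
$\M_2(B_\omega)$ be given. There is a separable unital $C^*$-subalgebra
$C\subset\M_2(B_\omega)$, containing their ranges and this subset, such that
$I=C\cap\jj$ has the following properties.
\begin{enumerate}
\item
$I$ is nonzero and stable. For every $c\in C\setminus I$, the algebra
$\overline{cIc^*}$ contains a stable $C^*$-subalgebra which is full in $I$.
In particular $C\subset\mm(I)$.
\item
The given maps are weakly nuclear as maps into $\mm(I)$.
\item
$K_*(I)\to K_*(\jj)$ is injective.
\end{enumerate}
Moreover, if $\psi$ is one of the given maps and $\p\colon A\to\mm(I)$ is a weakly
nuclear c.p.\ map with $\dot\p=\dot\psi$, then $\p(A)\subset C$ and $\p$ is tame.
\end{lem}
\begin{proof}
Let $c\in\M_2(B_\omega)\setminus\jj$ and $h\in\jj$ be positive.
We claim that there is $x\in\jj$ with
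\begin{equation}\label{witness}
x^*x=h,\qquad hx=0,\qquad xx^*\le Lc\quad\mbox{for some }L>0.
\end{equation}
Take a positive contraction $e\in\jj$ with $ec=ce$ and $eh=h$.
Then $b=(1-e)c$ satisfies $0\le b\le c$ and $hb=0$, and $(b-t)_+\notin\jj$ for some
$t>0$. Choose positive representatives $(b_m)$ and $(h_m)$.
Along $\omega$, the numbers $d_\tau((b_m-t)_+)$ are bounded below, while
$d_\tau((h_m-\e_m)_+)\to0$ for suitable $\e_m\to0$.
Strict comparison gives $x_m=(b_m-t)_+^{1/2}r_m$ with
$\lim_\omega\|x_m^*x_m-h_m\|=0$. Then $x=(x_m)$ satisfies $x^*x=h$ and
$xx^*\le Lb$ for some $L$, which proves the claim.

We construct increasing separable unital subalgebras $C_m$, starting from the given
data and a nonzero element of $\jj$.
Along with them we select increasing countable dense subsets $P_m\ni1$ of $(C_m)_+$ and
$P'_m$ of $(C_m\cap\jj)_+$. We put the following elements into $C_{m+1}$.
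\begin{itemize}
\item
An $x$ as in (\ref{witness}) for every $h\in P'_m$ and every $c=(c_0-t)_+\notin\jj$
with $c_0\in P_m$ and $t\geq0$ rational.
\item
The ranges of factorable maps into $\jj$ which approximate $x^*\psi(\,\cdot\,)x$,
for each given $\psi$ and each $x$ in a countable dense subset of $C_m\cap\jj$.
They exist by tameness, after compression by an approximate unit of $\jj$.
\item
A separable subalgebra of $\jj$ which kills the countable kernel of
$K_*(C_m\cap\jj)\to K_*(\jj)$.
\end{itemize}
Let $C$ be the closure of $\bigcup C_m$.
Then $I$ is the closure of $\bigcup(C_m\cap\jj)$, and the second and third
properties hold.

Let $c$ be one of the selected elements $(c_0-t)_+$ and put $H=\overline{cIc}$.
By (\ref{witness}), $H$ is full in $I$.
Given $h'\in H_+$, choose a selected $h$ close to $h'$ and the corresponding $x$.
If $u$ is far out in an approximate unit of $H$, then $x'=xu\in H$ satisfies
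$x'^*x'\approx h'$ and $h'x'\approx0$.
This is the Hjelmborg--R{\o}rdam criterion \cite{hr}, so $H$ is stable.
The case $c=1$ shows that $I$ is stable.
For an arbitrary $c\in C\setminus I$, some selected element has the form $w^*w$ with
$w=c^*r$ and $r\in C$. Indeed, it suffices to take
$\|cc^*-c_0\|<t$, with $t$ small.
The polar decomposition of $w^*r^*{}^{\!0}$ is not needed here: put
$w'=(cc^*)^{1/2}r$, so that $w'^*w'=w^*w$.
The partial isometry in the polar decomposition of $w'$ carries
$\overline{(w^*w)I(w^*w)}$ isomorphically onto a subalgebra of $\overline{cIc^*}$
which generates the same ideal. This proves the first property.

For the last assertion, let $(e_k)$ be an approximate unit of $I$ which is
quasicentral in $C$. Then
\[
\p(a)=\lim_k\bigl(e_k^{1/2}\p(a)e_k^{1/2}+(1-e_k)^{1/2}\psi(a)(1-e_k)^{1/2}\bigr).
\]
The first term is a nuclear map and the second is a tame map.
\end{proof}

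The summand $\sigma$ in (K4) can be removed by the general uniqueness theorem of
Szab\'o \cite{szabo}. The following elementary lemma is enough for us.

\begin{lem}\label{shift}
Let $\p,\sigma\colon A\to\mm(I)$ be $*$-homomorphisms, with $\dot\p$ absorbing and
$\sigma$ weakly nuclear. There are norm continuous paths of isometries
$S_t,R_t\in\mm(I)$, $t\geq0$, with $S_tS_t^*+R_tR_t^*=1$, such that
\[
\p_t=S_t\p(\,\cdot\,)S_t^*+R_t\sigma(\,\cdot\,)R_t^*
\]
satisfies $\dot\p_t=\dot\p$, and such that $\p_t(a)\to\p(a)$ and $S_tx\to x$ in norm
as $t\to\infty$, for $a\in A$ and $x\in I$.
\end{lem}
\begin{proof}
Take isometries $s_j\in\mm(I)$, $j\geq1$, with $\sum s_js_j^*=1$ strictly.
The $*$-homomorphism $\Sigma=\sum_js_j\sigma(\,\cdot\,)s_j^*$ is weakly nuclear.
It commutes with the copy of $\B(\ell_2)$ having the matrix units $s_is_j^*$.
By absorption, there is an isometry $V$ with $V\Sigma(a)-\p(a)V\in I$ for all $a$.
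Let $T\in\B(\ell_2)$ be the unilateral shift. Let $T_t\in\B(\ell_2)$ be a norm
continuous path of isometries with $T_t^*\to0$ strongly, obtained by rotating through
a sequence of isometries with orthogonal ranges.
Then $xT_t\to0$ for every $x\in I$.
So $V_t=VT_t$ satisfies $V_t^*x\to0$, and $V_t\Sigma(a)-\p(a)V_t$ belongs to $I$ and
tends to zero. Put $S_t=1-V_tV_t^*+V_tTV_t^*$ and $R_t=V_ts_1$.
Then $[S_t,\p(a)]$ and $R_t\sigma(a)-\p(a)R_t$ belong to $I$ and tend to zero,
and the assertions follow.
\end{proof}

\begin{prop}\label{ultra}
\begin{enumerate}
\item\label{uuni}
Let $\p,\psi\colon A\to B_\omega$ be tame unital $*$-homomorphisms such that
$Q\circ\p=Q\circ\psi$ is injective and $[\p(u_j)]=[\psi(u_j)]$ in
$K_1^\tau(B_\omega)$ for all $j$. Then they are approximately unitarily equivalent.
\item\label{uexi}
Let $\theta$ satisfy the two conditions in Theorem~\ref{main}(\ref{exi}), and let
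$\alpha$ be as there. Then there is a tame unital $*$-homomorphism
$\p\colon A\to B_\omega$ with $Q\circ\p=\theta$ and $[\p(u_j)]=\alpha[u_j]$ for all $j$.
\end{enumerate}
\end{prop}
\begin{proof}
We regard $B_\omega$ as the upper left corner of $\M_2(B_\omega)$.

\textbf{Ad}\,(\ref{uuni}):
Apply Lemma~\ref{model} to $\p$ and $\psi$.
Then $(\p,\psi)$ is a weakly nuclear Cuntz pair, and $\dot\p$ is absorbing by (K1).
The pair induces zero on $K$-theory, by (\ref{kj}) and the injectivity of
$K_*(I)\to K_*(\jj)$.
Take $\sigma$ and $v_m$ from (K4), and let $W_t$ be the unitary row $(S_t\ R_t)$ given
by Lemma~\ref{shift}. We have $W_t(\p\oplus\sigma)W_t^*\to\p$.
Since $\psi-\p$ takes values in $I$ and $S_txS_t^*\to x$ on $I$, we also have
$W_t(\psi\oplus\sigma)W_t^*\to\psi$.
Hence, for large $m$ and $t$, the unitary $W_tv_mW_t^*\in1+I$ approximately conjugates
$\p$ to $\psi$ on a given finite set containing $1$.
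It almost commutes with $1\oplus0$, so its upper left entry is close to a unitary in
$B_\omega$ which does the same.

\textbf{Ad}\,(\ref{uexi}):
Let $\psi$ be given by Proposition~\ref{lift}, and apply Lemma~\ref{model} to it.
The extension $\dot\psi=\theta\oplus0$ is absorbing by (K1).
Its boundary maps vanish after composition with $K_*(I)\to K_*(\jj)$, because
$K_1(N^\omega)=0$ and $\theta_*K_0(A)=\Z$ lifts to $K_0(B_\omega)$.
So they vanish. By (K2) and absorption, $\dot\psi$ lifts to a weakly nuclear
$*$-homomorphism $\p'$. By Lemma~\ref{model}, $\p'$ is a tame map into $\M_2(B_\omega)$.

By (\ref{kj}), there are unitary matrices $w_j$, equal to $1$ modulo $\jj$, such that
\[
[w_j]+[\tilde\p'(u_j)]=\alpha[u_j]\quad\mbox{in }K_1^\tau(B_\omega).
\]
Apply Lemma~\ref{model} anew, to $\p'$ and the entries of the $w_j$, and call the
resulting ideal $I$ again. By (K3), some weakly nuclear Cuntz pair
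$(\sigma_1,\sigma_2)$ sends each $[u_j]$ to $[w_j]\in K_1(I)$.
Apply Lemma~\ref{shift} to $\p'$ and $\sigma_2$, and put
\[
\p=S_0\p'(\,\cdot\,)S_0^*+R_0\sigma_1(\,\cdot\,)R_0^*.
\]
It is weakly nuclear and $\dot\p=\dot\p'$, so it is tame.
The pair $(\p,\p'_0)$ sends $[u_j]$ to $[w_j]$.
The pair $(\p'_0,\p')$ induces zero, since $\p'_t\to\p'$.
Hence $[\tilde\p(u_j)]=\alpha[u_j]$ in $K_1^\tau(B_\omega)$.

The projection $\p(1)$ has trace $1$. After a unitary conjugation, we may therefore
assume that $\p(1)=1\oplus0$. Then $Q\circ\p=\Ad v\circ\theta$ for a unitary
$v\in N^\omega$, and we conjugate once more by a unitary lift of $v^*$.
These conjugations change neither tameness nor the classes in $K_1^\tau(B_\omega)$.
\end{proof}

It remains to descend from $B_\omega$ to $B$.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Ad}\,(\ref{uni}):
Let $\p$ and $\psi$ be approximately unitarily equivalent. They are clearly weakly
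equivalent. For a unitary $u$ over $A$, the difference $[\p(u)]-[\psi(u)]$ is
represented by unitaries arbitrarily close to $1$. So it belongs to $\T$ and is
arbitrarily close to the identity there. Thus it is trivial.

Conversely, suppose that the two conditions hold. Both embeddings are tame as maps into
$B_\omega$. By weak equivalence, a unitary in $N^\omega$ conjugates $Q\circ\p$ to
$Q\circ\psi$. We lift it to $B_\omega$ and apply Proposition~\ref{ultra}(\ref{uuni}).
Unitaries in $B_\omega$ are represented by sequences of unitaries in $B$, so $\p$ and
$\psi$ are approximately unitarily equivalent in $B$.

\textbf{Ad}\,(\ref{exi}):
Suppose that $\theta$ is the pointwise $2$-norm limit of $\Ad v_m\circ\p$, where
$\p\colon A\to B$ is an embedding. The condition on $K_0$ is clear.
Given $E$ and $\e$, the same $\delta$ in Definition~\ref{def} works for all the maps
$\Ad v_m\circ\p$. For a fixed $x$, extend the approximating factorable maps to
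$\B(\hh)$ and take a point-ultraweak cluster point. Its restriction to $A$ is nuclear
and is within $\e$ of $x^*\theta(\,\cdot\,)x$ on $E$.
So $\theta$ has nuclear small corners.

For the converse and the last assertion, note that some $\alpha$ exists since $K_1(A)$
is free, and let $\alpha$ be given. We use a reparametrization argument as in \cite{gabe2}.
Represent the map $\p$ of Proposition~\ref{ultra}(\ref{uexi}) by maps
$\p_m\colon A\to B$ with $\|\p_m(a)\|\le\|a\|$.
Fix a countable dense unital $*$-subalgebra $A_0\subset A$ over $\mathbb Q[i]$ which
contains the entries of the $u_j$. For finite $E\subset A_0$, put
\[
\Delta_m(E,l)=\sup\{d_E(x^*\p_m(\,\cdot\,)x) :
x\in B,\ \|x\|\le1,\ \|x\|_2\le1/l\}.
\]
We have $\lim_l\lim_{m\to\omega}\Delta_m(E,l)=0$.
Otherwise, for some $\e>0$, the decreasing sets
$\Omega_l=\{m\geq l:\Delta_m(E,l)>\e\}$ would all belong to $\omega$.
Choosing a witness $x_m$ for each $m\in\Omega_l\setminus\Omega_{l+1}$, we would get
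$x\in J$ with $d_E(x^*\p(\,\cdot\,)x)\geq\e$ by Lemma~\ref{dist}, contrary to tameness.

The properties of $\p$ are now expressed by the $\omega$-limits of countably many
bounded sequences of numbers, namely:
\begin{itemize}
\item the defects of $\p_m|_{A_0}$ from being a unital $*$-homomorphism;
\item the numbers $\|\p_m(a)-\theta(a)\|_2$, $a\in A_0$, and $\Delta_m(E,l)$;
\item for each $j$, the errors in a pair of identities
$\p(u_j)=z_je^{2\pi ih_1}\cdots e^{2\pi ih_r}$ and $\sum_k\tau(h_k)=0$,
where $z_j$ is a unitary over $B$ representing $\alpha[u_j]$ and the $h_k$ are represented by
fixed bounded sequences.
\end{itemize}
Pass to a subsequence along which all of them converge to their $\omega$-limits.
Then every further subsequence defines a map $A\to B_\omega$ with the properties in
Proposition~\ref{ultra}(\ref{uexi}), and any two of these maps are approximately unitarily
equivalent. Consequently, for finite $E\subset A_0$ and $\e>0$, the maps $\p_m$ and
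$\p_{m'}$ are unitarily conjugate within $\e$ on $E$ once $m$ and $m'$ are large.
Indeed, exceptional pairs would give two inequivalent subsequences.

We can therefore choose $m_k\to\infty$ and unitaries $v_k\in B$ such that
$\Ad v_k\circ\p_{m_k}$ converges in norm at every point of $A_0$.
The limit extends to a unital $*$-homomorphism $\p_\infty\colon A\to B$.
It is weakly equivalent to $\theta$, and so is injective.
It satisfies $[\p_\infty(u_j)]=\alpha[u_j]$ in $K_1^\tau(B_\omega)$, and hence in
$K_1^\tau(B)$ by (\ref{kj}).
Since $\T$ and the $[u_j]$ generate $K_1^\tau(A)$, it induces $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{aut}]
By the Murray--von Neumann inequality, $\|x-\tau(x)\|_2$ is bounded by a constant times
$\max_{i=1,2}\|[x,\lambda(g_i)]\|_2$ on a free group factor with generators $g_i$.
Let $\theta$ be an isomorphism from a free group factor onto $N$, and suppose that
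$\Ad v_m\circ\theta$ converges in $2$-norm at the generators.
Then $(v_m)$ is Cauchy modulo scalars. So the limit is $\Ad v\circ\theta$ for a
unitary $v\in N$. In other words, weak equivalence to $\theta$ is the same as unitary
conjugacy. By Theorem~\ref{main}(\ref{uni}), the kernel of the homomorphism
$\Aut(B)\to\Out(N)\times G_n$ is thus $\overline{\mathrm{Inn}}(B)$.

Let $\theta\in\Aut(N)$ and $\alpha\in G_n$.
By Theorem~\ref{small}, the restrictions of $\theta$ and $\theta^{-1}$ to $B$ have nuclear
small corners. Theorem~\ref{main}(\ref{exi}) gives endomorphisms
$\p=\Ad v\circ\theta$ and $\psi=\Ad v'\circ\theta^{-1}$ of $B$ which induce $\alpha$ and
$\alpha^{-1}$, respectively.
Both $\psi\circ\p$ and $\p\circ\psi$ are approximately inner, by
Theorem~\ref{main}(\ref{uni}).
By Elliott's intertwining (Corollary 2.3.4 in \cite{rordam}), $\p$ is approximately
unitarily equivalent to an automorphism of $B$. This automorphism has the invariant
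$([\theta],\alpha)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bidual}]
Write $B^{**}=N\oplus M$, and let $\pi\colon B\to M\subset\B(\hh)$ be the second component.
Choose a net of contractions $x_i\in B$ which converges $*$-strongly to $0\oplus1$.
Then $\|x_i\|_2\to0$. By Theorem~\ref{small} and Lemma~\ref{dist}, $\pi$ is a point-ultraweak
limit of a bounded net of factorable maps into $M$.
Hence the product map on $B\otimes M'$ is continuous for the minimal tensor norm.
Extend it to a u.c.p.\ map on $B\otimes_{\min}\B(\hh)$.
The restriction to $1\otimes\B(\hh)$ is a conditional expectation onto $M'$.
So $M'$ is injective, and so is $M$.
\end{proof}

\end{document}
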